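\documentclass[reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{enumerate}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[left=3.5cm,right=3.5cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{remark}
\newtheorem*{remark-non}{Remark}

\DeclareMathOperator{\real}{Re}
\DeclareMathOperator{\imag}{Im}
\DeclareMathOperator{\vol}{vol}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sch}{\mathcal{S}}
\newcommand{\Ko}{K^{\circ}}

\title{Fourier uniqueness at the critical density for arbitrary norms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $K \subset \R^d$ be any symmetric convex body, $d \geq 13$. We show that a Schwartz function is stably determined by its restrictions to the surfaces $\sqrt{n}\,\partial K$, together with the restrictions of its Fourier transform to the polar surfaces $\sqrt{n}\,\partial \Ko$. For the Euclidean ball this was known through modular forms. More generally, uniqueness holds for any two sets that meet every ray with gaps at most $1$ in the squared norm and in the squared dual norm, and the number $1$ is optimal for every $K$. In all dimensions, the radii $n/\sqrt{n+100}$, which have the same density, can be used instead of $\sqrt n$. The proof rests on an uncertainty inequality for the generator of dilations, which we derive by transporting $|f|^2$ to $|\hat f|^2$ along a Schr\"odinger flow.
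\end{abstract}

\maketitle

\section{Introduction}

\subsection{Main result}

This paper determines how densely two families of hypersurfaces, modelled on an arbitrary convex body and on its polar, have to be spaced in order to force Fourier uniqueness. The answer does not depend on the body. It includes the endpoint in dimensions at least $13$, which we treat first. Smaller dimensions are the subject of \S\ref{sec:small}.

Let $K \subset \R^d$ be an origin-symmetric convex body, let $\Ko$ be its polar and let $\|\cdot\|_K$, $\|\cdot\|_{\Ko}$ be the mutually dual norms with these unit balls. No smoothness or strict convexity is assumed. For $\alpha>0$, we call a set $\Lambda \subset \R^d$ \emph{$\alpha$-dense for $K$} if, for every $\omega \in \partial K$, the set
\[
\{ w>0 \,:\, \sqrt{w}\,\omega \in \Lambda \}
\]
meets every subinterval of $(0,\infty)$ of length greater than $\alpha$. The basic example of a $1$-dense set is $\bigcup_{n \geq 1}\sqrt{n}\,\partial K$. We equip $\partial K$ with the cone measure $\sigma_K$ (see \S\ref{sec:notation}) and put, for $f \in \Sch(\R^d)$ and $r>0$,
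\[
E_r(f) = \int_{\partial K} |f(r\omega)|^2 \, d\sigma_K(\omega) + \int_{\partial \Ko} |\hat f(r\zeta)|^2 \, d\sigma_{\Ko}(\zeta).
\]

\begin{theorem}\label{thm:main}
Let $d \geq 13$ and let $K \subset \R^d$ be an origin-symmetric convex body.
\begin{enumerate}[(i)]
\item Let $\Lambda$ be $1$-dense for $K$ and let $\Lambda'$ be $1$-dense for $\Ko$. If $f \in \Sch(\R^d)$ vanishes on $\Lambda$ and $\hat f$ vanishes on $\Lambda'$, then $f=0$.
\item Every $f \in \Sch(\R^d)$ satisfies
\begin{equation}\label{eq:stable}
\|f\|_2^2 \leq 320\pi^4 \sum_{n=1}^{\infty} n^{d/2+3} E_{\sqrt n}(f).
\end{equation}
\item There are linear operators $B_n : L^2(\partial K) \to L^2(\R^d)$ and $\tilde B_n : L^2(\partial \Ko) \to L^2(\R^d)$, of norm $O(n^{d/4+3/2})$, such that
\begin{equation}\label{eq:formula}
f = \sum_{n=1}^{\infty} B_n\big(f(\sqrt n\,\cdot)\big) + \sum_{n=1}^{\infty} \tilde B_n\big(\hat f(\sqrt n\,\cdot)\big)
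\end{equation}
for every $f \in \Sch(\R^d)$, with absolute convergence in $L^2(\R^d)$.
\end{enumerate}
\end{theorem}

The density in part (i) is critical for every single body: by Theorem \ref{thm:sharp} in \S\ref{sec:sharp}, the statement becomes false if $1$ is replaced by any $\alpha>1$. For a concrete instance of Theorem \ref{thm:main}, take $K$ to be the cube.

\begin{corollary}
Let $d \geq 13$ and $f \in \Sch(\R^d)$. Suppose that $f(x)=0$ whenever $\max_i x_i^2$ is a positive integer and that $\hat f(\xi)=0$ whenever $(|\xi_1|+\dots+|\xi_d|)^2$ is a positive integer. Then $f=0$.
\end{corollary}

Some assumption on the dimension is needed. The odd function $\sin(\pi x^2)/\sinh(\pi x)$ is an eigenfunction of the Fourier transform on $\R$, see \cite[Thm.~7]{RV}. Hence so is $\sin(\pi|x|^2)/(|x|\sinh(\pi|x|))$ on $\R^3$, and Theorem \ref{thm:main} fails for $d=1$ and $d=3$. We do not know the smallest number that can replace $13$.

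\subsection{Context}

Radchenko and Viazovska \cite{RV} discovered that an even Schwartz function on the line can be recovered from the values $f(\sqrt n)$ and $\hat f(\sqrt n)$, $n \geq 0$. Stoller \cite{Stoller} proved a pointwise interpolation formula from the Euclidean spheres of radius $\sqrt n$ in $\R^d$, which for $d \geq 5$ needs no data at the origin. By a linear change of variables this covers the surfaces $\sqrt n\,\partial K$ and $\sqrt n\,\partial \Ko$ when $K$ is an ellipsoid. Both results come from modular forms. They rely on the action of $\mathrm{SL}_2$ generated by $|x|^2$ and the Laplacian, which has no counterpart for other norms. At this density, the only non-quadratic surfaces that seem to have been treated are those of Ramos and Stoller \cite[Thm.~2]{RamosStoller}, where the $n$th sphere may be displaced by less than $n^{-10n}$.

Analytic methods are more flexible, but have required denser sets. On the line, Kulikov, Nazarov and Sodin \cite{KNS} proved uniqueness for nodes that are asymptotically denser than $\sqrt n$ by any fixed factor, and non-uniqueness for nodes that are sparser by any fixed factor. Ramos and Sousa \cite{RamosSousa} adapted their technique to concentric Euclidean spheres. Adve \cite{Adve} obtained criteria for discrete subsets of $\R^d$ without symmetry, which give the correct exponents, but not the critical constants. Theorems \ref{thm:main} and \ref{thm:sharp} give the critical constant for every norm, together with uniqueness at that constant.

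\subsection{Ideas}

The proof plays two estimates for the generator of dilations
\[
A = -i\,(x\cdot\nabla + d/2)
\]
against each other. This operator does not involve $K$, it acts on each ray separately, and the Fourier transform only changes its sign.

\subsubsection{A lower bound from the zeros}
If $f$ has many zeros on each ray, then Wirtinger's inequality forces $Af$ to be large. The use of that inequality for Fourier uniqueness is due to Kulikov, Nazarov and Sodin \cite{KNS}, who apply it to $f$ itself. In \S\ref{sec:rays} we apply it in the variable $w=\|x\|_K^2$, in which the nodes are equally spaced. If $f$ vanishes on a $1$-dense set, the outcome is
\[
4\pi^2\int \|x\|_K^4|f(x)|^2\,dx \leq \|Af\|_2^2+\|f\|_2^2 .
\]

\subsubsection{An upper bound from optimal transport}
The symbol of $A$ is $2\pi x\cdot\xi$, and $|x\cdot\xi| \leq \|x\|_K\|\xi\|_{\Ko}$. This suggests an inequality in the opposite direction with the same leading constant. Since the leading terms cancel, we need that inequality with a favorable term of order zero, and for symbols that are merely Lipschitz.

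\begin{theorem}\label{thm:ineq}
Let $d \geq 1$ and let $K \subset \R^d$ be an origin-symmetric convex body. Then every $f \in \Sch(\R^d)$ satisfies
\begin{equation}\label{eq:ineq}
\|Af\|_2^2 + c_d\|f\|_2^2 \leq 2\pi^2\int \|x\|_K^4\,|f(x)|^2\,dx + 2\pi^2\int \|\xi\|_{\Ko}^4\,|\hat f(\xi)|^2\,d\xi ,
\end{equation}
where one can take $c_d=-5$ for all $d$ and $c_d=3/2$ for $d \geq 13$.
\end{theorem}

We prove Theorem \ref{thm:ineq} in \S\ref{sec:transport}. Position and frequency have no joint distribution to which the pointwise inequality could be applied. As a substitute, we join $|f|^2$ to $|\hat f|^2$ by a free Schr\"odinger evolution and apply the Benamou--Brenier inequality \cite{BB}. This produces a coupling of the two densities under which the mean of $2\pi x\cdot\xi$ is at least $\langle Af,f\rangle$. Hardy's inequality provides a surplus that grows with $d$. The hydrodynamic form of the Schr\"odinger equation goes back to Madelung \cite{Madelung}, and its relation to optimal transport is discussed in \cite{Renesse, Morato}. To pass from $A$ to $A^2$, we split $f$ according to the sign of $A$, using multipliers that are holomorphic in a strip.

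\subsection{General notation and a few preliminary facts}\label{sec:notation}

\subsubsection{Fourier transforms and dilations}
We use $\hat f(\xi)=\int f(x)e^{-2\pi i x\cdot\xi}dx$ and write $|x|$ for the Euclidean norm. The inner product and norm of $L^2$, also for vector-valued functions, are $\langle\cdot,\cdot\rangle$ and $\|\cdot\|_2$. With $D=(2\pi i)^{-1}\nabla$ we have $A=\pi(x\cdot D+D\cdot x)$. We regard $A$ as the self-adjoint generator of the unitary group $f \mapsto e^{ds/2}f(e^s\,\cdot)$. Consequently, the Fourier transform of $m(A)f$ is $m(-A)\hat f$, and in particular $\|A\hat f\|_2=\|Af\|_2$.

\subsubsection{Convex bodies}
For Borel sets $U \subset \partial K$ let $\sigma_K(U)=\frac d2\vol\{t\omega : 0\leq t\leq 1,\ \omega\in U\}$. Then
\begin{equation}\label{eq:polar}
\int_{\R^d}F(x)\,dx=\int_{\partial K}\int_0^\infty F(\sqrt w\,\omega)\,w^{d/2-1}\,dw\,d\sigma_K(\omega).
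\end{equation}
We use two classical results, see \cite{Schneider}. By John's theorem, a suitable linear image of $K$ satisfies
\begin{equation}\label{eq:john}
|x|^2\leq \sqrt d\,\|x\|_K^2, \qquad |\xi|^2\leq\sqrt d\,\|\xi\|_{\Ko}^2 \qquad (x,\xi\in\R^d).
\end{equation}
By the Blaschke--Santal\'o inequality, $\vol(K)\vol(\Ko)$ is at most the squared volume of the Euclidean unit ball, hence at most $4^d$.

\section{One-dimensional part}\label{sec:rays}

In this section we rewrite the terms of \eqref{eq:ineq} as integrals over rays. For $f\in\Sch(\R^d)$, $\omega\in\partial K$ and $w \geq 0$, let
\[
\psi_\omega(w)=w^{(d+2)/4}f(\sqrt w\,\omega).
\]
Then $\psi_\omega(0)=0$ and $\psi_\omega'(w)=O(w^{(d-2)/4})$ near zero, so that $\psi_\omega\in H^1(0,\infty)$ for every $d \geq 1$. By \eqref{eq:polar},
\begin{equation}\label{eq:mass}
\int_{\|x\|_K\geq r}|f(x)|^2dx=\int_{\partial K}\int_{r^2}^\infty\frac{|\psi_\omega(w)|^2}{w^2}\,dw\,d\sigma_K(\omega) \qquad (r \geq 0).
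\end{equation}
We define
\[
J_K(f)=\int_{\partial K}\int_0^\infty\big(|\psi_\omega'|^2-\pi^2|\psi_\omega|^2\big)\,dw\,d\sigma_K(\omega).
\]

\begin{lemma}\label{lem:identity}
For all $f\in\Sch(\R^d)$, we have
\[
4J_K(f)=\|Af\|_2^2+\|f\|_2^2-4\pi^2\int\|x\|_K^4|f(x)|^2dx .
\]
\end{lemma}

\begin{proof}
On each ray, $x\cdot\nabla=2w\,\partial_w$, so that $iAf(\sqrt w\,\omega)=w^{-(d+2)/4}(2w\psi_\omega'-\psi_\omega)$. By \eqref{eq:polar}, $\|Af\|_2^2$ is the integral over $\partial K$ of
\[
\int_0^\infty\Big|2\psi_\omega'-\frac{\psi_\omega}{w}\Big|^2dw
=\int_0^\infty\Big(4|\psi_\omega'|^2-\frac{2(|\psi_\omega|^2)'}{w}+\frac{|\psi_\omega|^2}{w^2}\Big)dw
=\int_0^\infty\Big(4|\psi_\omega'|^2-\frac{|\psi_\omega|^2}{w^2}\Big)dw .
\]
The integration by parts has no boundary terms, because $|\psi_\omega|^2/w=w^{d/2}|f(\sqrt w\,\omega)|^2$. Moreover, $\int\|x\|_K^4|f|^2dx=\iint|\psi_\omega|^2\,dw\,d\sigma_K$. Together with \eqref{eq:mass}, this gives the claim.
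\end{proof}

Wirtinger's inequality states that $\int_I|\psi'|^2\geq(\pi/|I|)^2\int_I|\psi|^2$ if $\psi\in H^1(I)$ vanishes at both ends of the interval $I$. We also need a version with boundary terms, which is a variant of \cite[Lemma 1]{KNS}.

\begin{lemma}\label{lem:wirtinger}
Let $0\leq u<v$ with $\Delta=v-u\leq1$. Let $\psi\in H^1(0,\infty)$ with $\psi(0)=0$. Then
\begin{align*}
\int_u^v\big(|\psi'|^2-\pi^2|\psi|^2\big)dw
&\geq\Big(\pi^2(\Delta^{-2}-1)u^2-\frac1{16}\Big)\int_u^v\frac{|\psi|^2}{w^2}dw\\
&\qquad-\frac{8\pi^4v^2}{\Delta^3}\big(|\psi(u)|^2+|\psi(v)|^2\big).
\end{align*}
\end{lemma}

\begin{proof}
All norms in this proof are those of $L^2(u,v)$. Let $\ell$ be the affine function that agrees with $\psi$ at $u$ and $v$. Since $\psi'-\ell'$ is orthogonal to the constants,
\[
\|\psi'\|^2\geq\|\psi'-\ell'\|^2\geq\frac{\pi^2}{\Delta^2}\|\psi-\ell\|^2\geq\frac{\pi^2}{\Delta^2}\|\psi\|^2-\frac{2\pi^2}{\Delta^2}\|\psi\|\,\|\ell\| .
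\]
The subtracted term is at most $\|\psi\|^2/(16v^2)+16\pi^4v^2\Delta^{-4}\|\ell\|^2$. By convexity, $\|\ell\|^2\leq\frac\Delta2(|\psi(u)|^2+|\psi(v)|^2)$. It remains to use that $u\leq w\leq v$ on the interval.
\end{proof}

\section{Proof of the main theorem}\label{sec:main-proof}

Here we deduce Theorem \ref{thm:main} from Theorem \ref{thm:ineq}. Apply Lemma \ref{lem:identity} to $(f,K)$ and to $(\hat f,\Ko)$ and add the results. Since $\|A\hat f\|_2=\|Af\|_2$, inequality \eqref{eq:ineq} becomes
\begin{equation}\label{eq:key}
J_K(f)+J_{\Ko}(\hat f)\leq\frac{1-c_d}{2}\,\|f\|_2^2 .
\end{equation}
For $d\geq13$, the right hand side is $-\frac14\|f\|_2^2$.

Let $f$ be as in part (i). For each $\omega \in \partial K$, the open set $\{w>0:\psi_\omega(w)\neq0\}$ is a disjoint union of intervals of length at most $1$, and $\psi_\omega$ vanishes at their endpoints. Wirtinger's inequality gives $J_K(f)\geq0$. In the same way, $J_{\Ko}(\hat f)\geq0$. By \eqref{eq:key}, $f=0$.

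For part (ii), apply Lemma \ref{lem:wirtinger} to $\psi_\omega$ on the intervals $[n,n+1]$, $n \geq 0$, sum over $n$ and integrate over $\partial K$. Do the same for $\hat f$ and $\Ko$. Using \eqref{eq:mass} and $|\psi_\omega(n)|^2=n^{d/2+1}|f(\sqrt n\,\omega)|^2$, we obtain
\[
J_K(f)+J_{\Ko}(\hat f)\geq-\frac18\|f\|_2^2-8\pi^4\sum_{n=1}^\infty\big(n^2+(n+1)^2\big)\,n^{d/2+1}E_{\sqrt n}(f).
\]
As $n^2+(n+1)^2\leq5n^2$, comparison with \eqref{eq:key} yields \eqref{eq:stable}.

Part (iii) follows by the usual frame argument, as in \cite{KNS}. Let $\mathcal V$ be the Hilbert sum over $n\geq1$ of the spaces $L^2(\partial K)\oplus L^2(\partial\Ko)$, where the squared norm of the $n$th summand has weight $n^{d/2+3}$. Let $T:\Sch(\R^d)\to\mathcal V$ send $f$ to the sequence of pairs $(f(\sqrt n\,\cdot),\hat f(\sqrt n\,\cdot))$. By \eqref{eq:stable}, the map $Tf\mapsto f$ is well defined and bounded on the image of $T$. Extend it by continuity to the closure of the image and by zero to the orthogonal complement. The restrictions $B_n,\tilde B_n$ of this extension to the summands have the stated norms and satisfy \eqref{eq:formula}. The convergence is absolute because $E_{\sqrt n}(f)$ decays rapidly. \qed

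\section{Dimensions below 13}\label{sec:small}

In small dimensions, the right hand side of \eqref{eq:key} has the wrong sign. A summable shortening of the gaps makes up for this. Let
\[
r_n=\frac{n}{\sqrt{n+100}},\qquad\text{so that}\qquad r_n^2=n-100+O(1/n).
\]
The counting functions of the sequences $(r_n)$ and $(\sqrt n)$ differ by a bounded amount.

\begin{theorem}\label{thm:small}
There is an absolute constant $C$ such that, for every $d\geq1$, every origin-symmetric convex body $K\subset\R^d$ and every $f\in\Sch(\R^d)$,
\[
\|f\|_2^2\leq C\sum_{n=1}^\infty n^2\,r_n^{d+2}\,E_{r_n}(f).
\]
In particular, a formula of the shape \eqref{eq:formula} holds with $r_n$ in place of $\sqrt n$.
\end{theorem}

\begin{proof}
Put $w_n=r_n^2$ for $n \geq 0$. Then
\[
\Delta_n=w_{n+1}-w_n=1-y_n,\qquad y_n=\frac{100^2}{(n+100)(n+101)},
\]
so that $\frac1{101}\leq\Delta_n<1$. From $\Delta_n^{-2}-1\geq y_n(1-y_n)^{-2}$ we get
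\[
\pi^2(\Delta_n^{-2}-1)\,w_n^2\geq\pi^2\Big(\frac{100n^2}{n^2+201n+100}\Big)^2 .
\]
The right hand side increases with $n$ and exceeds $6$ for $n=2$. Note also that $r_2<1/5$. We apply Lemma \ref{lem:wirtinger} on the intervals $[w_n,w_{n+1}]$, $n \geq 0$, and argue as in \S\ref{sec:main-proof}. This gives, with an absolute constant $C'$,
\begin{align*}
J_K(f)+J_{\Ko}(\hat f)&\geq6\int_{\|x\|_K\geq1/5}|f|^2dx+6\int_{\|\xi\|_{\Ko}\geq1/5}|\hat f|^2d\xi\\
&\qquad-\frac18\|f\|_2^2-C'\sum_{n=1}^\infty n^2r_n^{d+2}E_{r_n}(f).
\end{align*}
Let $P_1$ and $P_2$ be the orthogonal projections onto the functions with support in $\frac15K$ and with Fourier support in $\frac15\Ko$, respectively. Computing the Hilbert--Schmidt norm, we find
\[
\|P_1P_2\|\leq5^{-d}\big(\vol(K)\vol(\Ko)\big)^{1/2}\leq\tfrac25 .
\]
Any two orthogonal projections satisfy $\|P_1+P_2\|\leq1+\|P_1P_2\|$. Hence the two integrals above have sum at least $\frac35\|f\|_2^2$. On the other hand, \eqref{eq:key} with $c_d=-5$ gives $J_K(f)+J_{\Ko}(\hat f)\leq3\|f\|_2^2$. Since $\frac{18}5-\frac18>3$, the estimate follows. The formula is deduced from it as in \S\ref{sec:main-proof}.
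\end{proof}

\section{Transport from position to frequency}\label{sec:transport}

This section contains the proof of Theorem \ref{thm:ineq}. We construct the coupling in \S\ref{sec:coupling} and deduce an inequality that is linear in $A$ in \S\ref{sec:linear}. The multipliers studied in \S\ref{sec:multipliers} allow us to square it in \S\ref{sec:squaring}.

\subsection{Quadratic forms}
Let $\mathcal H$ be the Hilbert space of all $g\in L^2(\R^d)$ with $xg,\,Dg\in L^2$. It contains $\Sch(\R^d)$ as a dense subspace. On $\mathcal H$ we have the continuous quadratic forms
\[
A[g]=2\pi\real\langle xg,Dg\rangle,\qquad
W[g]=\pi\int\|x\|_K^2|g|^2dx+\pi\int\|\xi\|_{\Ko}^2|\hat g|^2d\xi .
\]
If $g\in\mathcal H$ lies in the domain of $A$, then $A[g]=\langle Ag,g\rangle$. Indeed, for $k\in\Sch(\R^d)$ we have $\pi\langle xg,Dk\rangle+\pi\langle Dg,xk\rangle=\langle g,Ak\rangle=\langle Ag,k\rangle$, and we may let $k\to g$ in $\mathcal H$.

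For $f\in\Sch(\R^d)$, we write $Wf=\pi\|x\|_K^2f+\pi\|D\|_{\Ko}^2f$, where the second operator is a Fourier multiplier. The right hand side of \eqref{eq:ineq} is at least $\|Wf\|_2^2$. It therefore suffices to prove
\begin{equation}\label{eq:goal}
\|Af\|_2^2+c_d\|f\|_2^2\leq\|Wf\|_2^2 .
\end{equation}

\subsection{The coupling}\label{sec:coupling}
We use the Benamou--Brenier inequality in the following form, see \cite{BB} and \cite[Thm.~8.3.1]{AGS}. Let $(\rho_t)_{0\leq t\leq1}$ be a narrowly continuous family of probability densities on $\R^d$ with finite second moments. Suppose that $\partial_t\rho_t+\operatorname{div}(\rho_tv_t)=0$ in the sense of distributions, for a Borel vector field $v$ with $\int_0^1\int|v_t|^2\rho_t<\infty$. Then there is a probability measure $\gamma$ on $\R^d\times\R^d$ with marginals $\rho_0$ and $\rho_1$ such that
\begin{equation}\label{eq:BB}
\int|x-\xi|^2\,d\gamma(x,\xi)\leq\int_0^1\!\!\int|v_t|^2\rho_t\,dx\,dt .
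\end{equation}

For $g\in\Sch(\R^d)$ and $t\in[0,1]$, let
\[
U_tg=e^{-\pi it|D|^2}\big(e^{-\pi i|x|^2}g\big)\in\Sch(\R^d).
\]
Each $U_t$ is unitary. From $De^{-\pi i|x|^2}=e^{-\pi i|x|^2}(D-x)$ and $xe^{-\pi it|D|^2}=e^{-\pi it|D|^2}(x+tD)$ we obtain
\begin{equation}\label{eq:intertwine}
DU_tg=U_t(D-x)g,\qquad xU_tg=U_t\big((1-t)x+tD\big)g .
\end{equation}
Since $e^{-\pi i|D|^2}$ is convolution with $e^{-\pi id/4}e^{\pi i|x|^2}$, we also have
\begin{equation}\label{eq:ends}
|U_0g|=|g|,\qquad|U_1g|=|\hat g| .
\end{equation}

\begin{proposition}\label{prop:coupling}
Let $g\in\Sch(\R^d)$ with $\|g\|_2=1$. There is a probability measure $\gamma$ on $\R^d\times\R^d$ with marginals $|g|^2$ and $|\hat g|^2$ such that
\[
2\pi\int x\cdot\xi\,d\gamma(x,\xi)\geq A[g]+\frac1{4\pi}\int_0^1\big\|\nabla|U_tg|\big\|_2^2\,dt .
\]
\end{proposition}

\begin{proof}
The function $u=U_tg$ solves $\partial_tu=\frac{i}{4\pi}\nabla^2u$. Hence $\rho=|u|^2$ and $j=\frac1{2\pi}\imag(\bar u\nabla u)$ satisfy $\partial_t\rho+\operatorname{div}j=0$. Put $v=j/\rho$ where $u\neq0$ and $v=0$ elsewhere, so that $j=\rho v$. Where $u\neq0$, we have $\bar u\nabla u=|u|\nabla|u|+2\pi ij$, and therefore
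\[
|v|^2\rho=|Du|^2-\frac1{4\pi^2}\big|\nabla|u|\big|^2 .
\]
The same holds almost everywhere on $\{u=0\}$, where both gradients vanish almost everywhere. By \eqref{eq:BB}, \eqref{eq:intertwine} and \eqref{eq:ends}, there is a measure $\gamma$ with the required marginals and
\[
\int|x-\xi|^2d\gamma\leq\|(D-x)g\|_2^2-\frac1{4\pi^2}\int_0^1\big\|\nabla|U_tg|\big\|_2^2\,dt .
\]
The left hand side equals $\|xg\|_2^2+\|Dg\|_2^2-2\int x\cdot\xi\,d\gamma$. The first term on the right equals $\|xg\|_2^2+\|Dg\|_2^2-A[g]/\pi$. The claim follows.
\end{proof}

\subsection{A linear inequality}\label{sec:linear}
Let $\beta_1=\beta_2=0$ and
\[
\beta_d=(d-2)\Big(\frac{3}{4\sqrt d+2}\Big)^{1/2}\qquad(d\geq3).
\]

\begin{proposition}\label{prop:linear}
For all $g,h\in\mathcal H$ and both signs, we have
\begin{equation}\label{eq:linear}
\pm A[g]+\beta_d\real\langle g,h\rangle\leq W[g]+W[h].
\end{equation}
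\end{proposition}

\begin{proof}
By density we may take $g,h\in\Sch(\R^d)$. Complex conjugation changes the sign of $A[\cdot]$, and it preserves $W[\cdot]$ because $\Ko=-\Ko$. It therefore suffices to treat the plus sign. For an invertible matrix $L$, the unitary map $g\mapsto|\det L|^{1/2}g\circ L$ preserves $A[\cdot]$ and carries the form $W$ of $K$ to that of $L^{-1}K$. So we may also assume \eqref{eq:john}.

We integrate the inequality $2x\cdot\xi\leq\|x\|_K^2+\|\xi\|_{\Ko}^2$ against the measure of Proposition \ref{prop:coupling}. By homogeneity, this gives
\begin{equation}\label{eq:young}
W[g]-A[g]\geq\frac1{4\pi}\int_0^1\big\|\nabla|U_tg|\big\|_2^2\,dt\geq0
\end{equation}
for all $g\in\Sch(\R^d)$, which settles the case $d\leq2$.

Let $d\geq3$ and $\lambda>0$. By Hardy's inequality and the arithmetic-geometric mean inequality,
\[
\frac{4}{(d-2)^2}\big\|\nabla|U_tg|\big\|_2^2\geq\int\frac{|U_tg|^2}{|x|^2}dx\geq2\lambda\real\langle U_tg,U_th\rangle-\lambda^2\|xU_th\|_2^2 .
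\]
Here $\langle U_tg,U_th\rangle=\langle g,h\rangle$. Using \eqref{eq:intertwine}, then \eqref{eq:john} and \eqref{eq:young} for $h$, we get
\[
\int_0^1\|xU_th\|_2^2\,dt=\frac13\Big(\|xh\|_2^2+\|Dh\|_2^2+\frac{A[h]}{2\pi}\Big)\leq\frac{2\sqrt d+1}{6\pi}\,W[h].
\]
Altogether,
\[
W[g]-A[g]\geq\frac{(d-2)^2}{16\pi}\Big(2\lambda\real\langle g,h\rangle-\lambda^2\,\frac{2\sqrt d+1}{6\pi}\,W[h]\Big).
\]
For $\lambda=8\pi\beta_d/(d-2)^2$, the right hand side equals $\beta_d\real\langle g,h\rangle-W[h]$.
\end{proof}

\subsection{Multipliers that are holomorphic in a strip}\label{sec:multipliers}
Call a function \emph{admissible} if it is holomorphic in a neighborhood of the strip $|\imag z|\leq1$ and has at most polynomial growth in that strip. The next lemma uses nothing about the two norms except their homogeneity.

\begin{lemma}\label{lem:multipliers}
Let $m_1,\dots,m_k$ and $M$ be admissible and suppose that
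\[
\sum_{j=1}^k|m_j(z)|^2\leq\real M(z)\qquad\text{whenever}\quad\imag z=\pm1 .
\]
Then, for every $f\in\Sch(\R^d)$, the functions $m_j(A)f$ lie in $\mathcal H$ and in the domain of $A$, and
\[
\sum_{j=1}^kW[m_j(A)f]\leq\real\langle Wf,M(A)f\rangle .
\]
\end{lemma}

\begin{proof}
For $\theta\in S^{d-1}$, consider the Mellin transform
\[
F(z,\theta)=\frac1{\sqrt{2\pi}}\int_\R e^{ds/2}f(e^s\theta)\,e^{-izs}\,ds .
\]
For real $z=\tau$, it extends to a unitary map $L^2(\R^d)\to L^2(\R\times S^{d-1})$ that turns $A$ into multiplication by $\tau$. As $f$ is a Schwartz function, $F$ is holomorphic for $\imag z>-d/2$. It decays rapidly as $|\real z|\to\infty$, uniformly in $\theta$ and in $0\leq\imag z\leq1$.

Let $m$ be admissible. Then $m(A)f$ lies in the domain of $A$. Moving the contour in the inversion formula to the line $\imag z=1$ gives
\[
e^{ds/2}\,(m(A)f)(e^s\theta)=\frac{e^{-s}}{\sqrt{2\pi}}\int_\R m(\tau+i)F(\tau+i,\theta)\,e^{i\tau s}\,d\tau .
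\]
Thus $\|x\|_K\,m(A)f$ lies in $L^2$ and has Mellin transform $\|\theta\|_K\,m(\tau+i)F(\tau+i,\theta)$. We use this for $m=m_j$, $m=M$ and $m=1$. With $\mu(\tau)=\int_{S^{d-1}}\|\theta\|_K^2|F(\tau+i,\theta)|^2d\theta$, we find
\begin{align*}
\sum_j\int\|x\|_K^2\,|m_j(A)f|^2dx&=\int_\R\sum_j|m_j(\tau+i)|^2\mu(\tau)\,d\tau\\
&\leq\int_\R\real M(\tau+i)\,\mu(\tau)\,d\tau=\real\big\langle\|x\|_K^2f,M(A)f\big\rangle .
\end{align*}
Now repeat the argument with $\hat f$, $\Ko$ and the functions $m_j(-z)$, $M(-z)$. This uses the hypothesis on the line $\imag z=-1$ and gives the corresponding statements on the Fourier side. Adding the two inequalities proves the lemma.
\end{proof}

\subsection{Squaring the linear inequality}\label{sec:squaring}
In the strip $|\imag z|<\sqrt3$, the function $z^2+3$ has positive real part. Let $R(z)$ be its principal square root. Since $(R+z)(R-z)=3$, the functions $R\pm z$ have no zeros in the strip, and they are positive on $\R$. So there are admissible functions $m_\pm$, positive on $\R$, with
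\[
m_\pm(z)^2=\tfrac12\big(R(z)\pm z\big).
\]
Fix $f\in\Sch(\R^d)$ and put
\[
g_\pm=m_\pm(A)f,\qquad h_\pm=(m_\pm/R)(A)f .
\]
From $m_+^2-m_-^2=z$ and $m_+^2+m_-^2=R$ we get
\begin{equation}\label{eq:sums}
A[g_+]-A[g_-]=\|Af\|_2^2,\qquad\langle g_+,h_+\rangle+\langle g_-,h_-\rangle=\|f\|_2^2 .
\end{equation}

To apply Lemma \ref{lem:multipliers}, let $z=\tau\pm i$ with $\tau \in \R$, and write
\[
S=|m_+(z)|^2+|m_-(z)|^2,\qquad Q=|R(z)|^2=\big((\tau^2+2)^2+4\tau^2\big)^{1/2}.
\]
We have $\tau^2+2\leq Q\leq\tau^2+4$, so that $q=\frac12(\tau^2+4-Q)$ lies in $[0,1]$. By the parallelogram law,
\[
4S^2=\big(|R+z|+|R-z|\big)^2=2Q+2|z|^2+6,\qquad\text{that is,}\qquad S^2=Q+q=\tau^2+4-q .
\]
Since $Q\geq2$, it follows that
\begin{equation}\label{eq:S}
S^2\leq\tau^2+4,\qquad
\Big(S+\frac SQ\Big)^2=\tau^2+6-q+\frac{2q}{Q}+\frac1Q+\frac{q}{Q^2}\leq\tau^2+\frac{27}4 .
\end{equation}
For $b>1$, the principal root $M_b(z)=(z^2+b)^{1/2}$ is admissible and has positive real part. For $z=\tau\pm i$ it satisfies
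\begin{equation}\label{eq:M}
(\real M_b(z))^2\geq\real\big(M_b(z)^2\big)=\tau^2-1+b .
\end{equation}
Moreover, $\|M_b(A)f\|_2^2=\|Af\|_2^2+b\|f\|_2^2$, so that
\begin{equation}\label{eq:CS}
2\real\langle Wf,M_b(A)f\rangle\leq\|Wf\|_2^2+\|Af\|_2^2+b\|f\|_2^2 .
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:ineq}]
By \eqref{eq:S} and \eqref{eq:M}, Lemma \ref{lem:multipliers} applies to the two functions $m_\pm$ with $M=M_5$. Using \eqref{eq:sums} and Proposition \ref{prop:linear} with $h=0$, we obtain
\[
\|Af\|_2^2\leq W[g_+]+W[g_-]\leq\real\langle Wf,M_5(A)f\rangle .
\]
In view of \eqref{eq:CS}, this proves \eqref{eq:goal} with $c_d=-5$.

Likewise, Lemma \ref{lem:multipliers} applies to the four functions $m_\pm$, $m_\pm/R$ with $M=M_{31/4}$. We use \eqref{eq:linear} for $(g_+,h_+)$ with the plus sign and for $(g_-,h_-)$ with the minus sign. By \eqref{eq:sums}, the sum of the two inequalities gives
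\[
\|Af\|_2^2+\beta_d\|f\|_2^2\leq\sum_\pm\big(W[g_\pm]+W[h_\pm]\big)\leq\real\langle Wf,M_{31/4}(A)f\rangle .
\]
By \eqref{eq:CS}, inequality \eqref{eq:goal} holds with the constant $2\beta_d-31/4$. Finally, $\beta_d$ increases with $d$, and $\beta_{13}^2=363/(4\sqrt{13}+2)>22$. Hence $2\beta_d-31/4>\sqrt{88}-31/4>3/2$ for all $d\geq13$.
\end{proof}

\section{Optimality of the density}\label{sec:sharp}

We finish by showing that no choice of $K$ allows larger gaps in part (i) of Theorem \ref{thm:main}.

\begin{theorem}\label{thm:sharp}
Let $d\geq1$, let $K\subset\R^d$ be an origin-symmetric convex body and let $\alpha>1$. There is a nonzero $f\in\Sch(\R^d)$ such that the zero set of $f$ is $\alpha$-dense for $K$ and the zero set of $\hat f$ is $\alpha$-dense for $\Ko$.
\end{theorem}

\begin{proof}
Fix $\varepsilon\in(0,1/8)$ with $(1+\varepsilon)(1+4\varepsilon)\leq\alpha$. Choose a norm whose square $H$ is smooth with positive definite Hessian away from the origin and satisfies $(1+\varepsilon)^{-1}\leq H(x)/\|x\|_K^2\leq1+\varepsilon$. (Average $\|Lx\|_K^2$ smoothly over matrices $L$ near the identity and add a small multiple of $|x|^2$.) The square $H^*$ of the dual norm satisfies the same bounds relative to $\Ko$. It suffices to find $f \neq 0$ such that, on each ray, the zeros of $f$ leave gaps at most $1+4\varepsilon$ in the variable $H$, and those of $\hat f$ leave gaps at most $1+4\varepsilon$ in the variable $H^*$. All functions below are real and even, and so are their Fourier transforms.

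\emph{Building blocks.} Let $\chi\in C_c^\infty((1/2,4))$ satisfy $0\leq\chi\leq1$ and $\chi=1$ on $[1,2]$. For $j\geq0$, put
\[
F_j(x)=\chi(2^{-j}H(x))\cos(\pi H(x)).
\]
For $\xi\neq0$, the phase $H(x)-2x\cdot\xi$ has a unique critical point $x_\xi$. It is nondegenerate, it satisfies $H(x_\xi)=H^*(\xi)$, and the critical value is $-H^*(\xi)$. We rescale $x$ and $\xi$ by $2^{j/2}$ and apply stationary and non-stationary phase \cite[\S7.7]{Hormander} with large parameter $2^j$. This gives
\[
\hat F_j(\xi)=a(\xi)\,\chi(2^{-j}H^*(\xi))\cos\big(\pi H^*(\xi)-\tfrac{\pi d}4\big)+e_j(\xi).
\]
Here $a(\xi)=\det(\frac12H''(x_\xi))^{-1/2}$ is positive, continuous and homogeneous of degree zero. The error satisfies $|e_j|\leq C2^{-j}$ everywhere and, for every $N$,
\[
|e_j(\xi)|\leq C_N(2^j+|\xi|^2)^{-N}\qquad\text{if}\quad H^*(\xi)\notin[2^{j-2},2^{j+3}].
\]
In particular, there is $b>0$ such that $\sum_j|F_j|\leq b/3$ and $\sum_j|\hat F_j|\leq b/3$ on $\R^d$.

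\emph{Choice of parameters.} Let $\delta=\frac14\sin(\pi\varepsilon)\min(1,\inf a)$. Consider the shells $\Omega_j=\{2^j\leq H<2^{j+1}\}$ and $\Omega_j^*=\{2^j\leq H^*<2^{j+1}\}$. The numbers
\[
\eta_j=\sup_{\Omega_j^*}\sum_{|i-j|>3}|e_i|
\]
are $O(2^{-Nj})$ for every $N$. Choose $j_0\geq3$ so that
\begin{equation}\label{eq:j0}
\eta_j\leq\delta\quad\text{and}\quad j^3\sum_{|i-j|\leq3}\|e_i\|_\infty\leq\delta\qquad\text{for all } j\geq j_0 .
\end{equation}
Let $\varphi\in C_c^\infty(\R^d)$ be real and even, with $\varphi=1$ wherever $\min(H,H^*)\leq2^{j_0}+2$. Put $G(x)=b\,\varphi(x)\cos(\pi k|x|^2)$. Then $\|\hat G\|_\infty\leq bk^{-d/2}\|\hat\varphi\|_1$. We fix $k$ so large that $\|\hat G\|_\infty\leq\min(\delta,b/3)$, and that $\cos(\pi k|x|^2)$ takes every value in $[-1,1]$ on each segment of a ray along which $H$ or $H^*$ varies by $\varepsilon$.

For $j\geq j_0$, let $t_j$ be the supremum, over $i\geq j$, of the numbers $\eta_i/\delta$ and $\sup_{\Omega_i\cup\Omega_i^*}|\hat G|/\delta$. The sequence $(t_j)$ is non-increasing, at most $1$, and $O(2^{-Nj})$ for every $N$. Define
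\[
s_j=1\quad(j\leq j_0),\qquad s_{j+1}=\max\Big(\frac{s_j}{j+1},\,t_{j+1}\Big)\quad(j\geq j_0).
\]
This sequence is positive and non-increasing. For $j\geq j_0$ it satisfies $s_j\geq t_j$ and $s_{j-3}\leq j^3s_j$. It is also $O(2^{-Nj})$ for every $N$, as one sees by induction once $j+1\geq2^N$. Each Schwartz seminorm of $F_j$ grows at most like a power of $2^j$. Hence
\[
f=\sum_{j=0}^\infty s_jF_j+G+\hat G
\]
is a Schwartz function, and $\hat f=\sum_js_j\hat F_j+G+\hat G$.

\emph{Sign changes.} We treat $\hat f$ on a fixed ray. The argument for $f$ is the same, without the errors $e_j$. Where $H^*\leq2^{j_0}+2$, we have $|\hat f-b\cos(\pi k|\xi|^2)|\leq2b/3$. In this region, $\hat f$ therefore changes sign on every segment along which $H^*$ varies by $\varepsilon$. In particular, $f\neq0$.

Now let $w\geq2^{j_0}+1$ be a zero of $\cos(\pi w-\pi d/4)$. On either side of the point where $H^*=w$, choose a point $\xi$ of the ray with $\varepsilon\leq|H^*(\xi)-w|\leq2\varepsilon$ and $G(\xi)=0$. If $\xi\in\Omega_j^*$, then $j\geq j_0$, and the main term
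\[
a(\xi)\cos\big(\pi H^*(\xi)-\tfrac{\pi d}4\big)\sum_is_i\,\chi(2^{-i}H^*(\xi))
\]
of $\hat f(\xi)$ has modulus at least $4\delta s_j$. By \eqref{eq:j0} and the choice of $(s_j)$, each of the three remaining contributions
\[
\sum_{|i-j|\leq3}s_ie_i(\xi),\qquad\sum_{|i-j|>3}s_ie_i(\xi),\qquad\hat G(\xi)
\]
has modulus at most $\delta s_j$. So $\hat f$ has opposite signs at the two chosen points, and it has a zero with $|H^*-w|\leq2\varepsilon$. As the numbers $w$ are spaced by $1$, all gaps are at most $1+4\varepsilon$.
\end{proof}

\begin{remark-non}
The zero sets in Theorem \ref{thm:sharp} are not unions of exact dilates of $\partial K$ and $\partial\Ko$. For the Euclidean ball, exact dilates also give non-uniqueness. Let $p$ be a nonzero homogeneous harmonic polynomial of degree $m$, and let $\vartheta\in(0,\pi/2)$ satisfy $(d/2+m)\vartheta\in\pi\Z$. By the Hecke--Bochner identity,
\[
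p(x)\,e^{-\pi|x|^2\cos\vartheta}\sin(\pi|x|^2\sin\vartheta)
\]
is an eigenfunction of the Fourier transform. It vanishes at the radii $\sqrt{\alpha n}$ with $\alpha=1/\sin\vartheta$, and these values of $\alpha$ are dense in $(1,\infty)$. For a general body, we do not know whether the particular surfaces $\sqrt{\alpha n}\,\partial K$ and $\sqrt{\alpha n}\,\partial\Ko$ can form a uniqueness pair for some $\alpha>1$.
\end{remark-non}

\begin{thebibliography}{99}

\bibitem{Adve}
A.~Adve.
\newblock {\em Density criteria for Fourier uniqueness phenomena in $\mathbf R^d$.}
\newblock arXiv:2306.07475, 2023.

\bibitem{AGS}
L.~Ambrosio, N.~Gigli, and G.~Savar\'e.
\newblock {\em Gradient Flows in Metric Spaces and in the Space of Probability Measures.}
\newblock Second edition, Birkh\"auser, 2008.

\bibitem{BB}
J.-D.~Benamou and Y.~Brenier.
\newblock {\em A computational fluid mechanics solution to the Monge--Kantorovich mass transfer problem.}
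\newblock Numerische Mathematik, 84:375--393, 2000.

\bibitem{Hormander}
L.~H\"ormander.
\newblock {\em The Analysis of Linear Partial Differential Operators I.}
\newblock Second edition, Springer, 1990.

\bibitem{KNS}
A.~Kulikov, F.~Nazarov, and M.~Sodin.
\newblock {\em Fourier uniqueness and non-uniqueness pairs.}
\newblock arXiv:2306.14013, 2023.

\bibitem{Madelung}
E.~Madelung.
\newblock {\em Quantentheorie in hydrodynamischer Form.}
\newblock Zeitschrift f\"ur Physik, 40:322--326, 1927.

\bibitem{Morato}
L.~M.~Morato.
\newblock {\em A note on free time evolution of the quantum wave function and optimal transportation.}
\newblock arXiv:2206.04338, 2022.

\bibitem{RV}
D.~Radchenko and M.~Viazovska.
\newblock {\em Fourier interpolation on the real line.}
\newblock Publications math\'ematiques de l'IH\'ES, 129:51--81, 2019.

\bibitem{RamosSousa}
J.~P.~G.~Ramos and M.~Sousa.
\newblock {\em On Pauli pairs and Fourier uniqueness problems.}
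\newblock arXiv:2410.12065, 2024.

\bibitem{RamosStoller}
J.~P.~G.~Ramos and M.~Stoller.
\newblock {\em Perturbed Fourier uniqueness and interpolation results in higher dimensions.}
\newblock arXiv:2103.12015, 2021.

\bibitem{Renesse}
M.-K.~von Renesse.
\newblock {\em An optimal transport view on Schr\"odinger's equation.}
\newblock arXiv:0804.4621, 2008.

\bibitem{Schneider}
R.~Schneider.
\newblock {\em Convex Bodies: The Brunn--Minkowski Theory.}
\newblock Second edition, Cambridge University Press, 2014.

\bibitem{Stoller}
M.~Stoller.
\newblock {\em Fourier interpolation from spheres.}
\newblock Transactions of the American Mathematical Society, 374:8045--8079, 2021.

\end{thebibliography}

\end{document}
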